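# Stable cohomology of the Emerton–Gee stack of mod $p$ Galois representations for $GL_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finite extension of $\mathbb Q_p$ of degree $d$, with residue field $\mathbb F_q$. Let $\mathcal X_n$ be the reduced Emerton–Gee stack of $n$-dimensional mod $p$ representations of $\mathrm{Gal}(\overline K/K)$. We compute the $\ell$-adic cohomology of $\mathcal X_n$, for $\ell\neq p$, in degrees at most $2d+2-n^2$. It is the cohomology of the space of maps from the classifying space of the discretized tame Weil group to $BU(n)$. Rationally, this gives a formula of Atiyah–Bott type. For the proof, we determine which étale $(\varphi,\Gamma)$-modules over a valued coefficient field of characteristic $p$ extend over the valuation ring.

**Contents**

1. Introduction
2. Some reminders on families of mod $p$ Galois representations
3. The height of an étale $\varphi$-module
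4. The decomposition into layers
5. The cohomology of a layer
6. Relation to the tame Weil group
7. Appendix: A valuative criterion for étale $(\varphi,\Gamma)$-modules

## 1 Introduction

Let $p$ be a prime, let $k=\overline{\mathbb F}_p$, and let $K/\mathbb Q_p$ be an extension of degree $d$ with residue field $\mathbb F_q$. Emerton and Gee [EG23] constructed an algebraic stack $\mathcal X_n$ of finite type over $k$ whose $k$-points are the continuous representations $G_K\to GL_n(k)$. Its irreducible components are labelled by Serre weights, and the functions on sufficiently generic components form Hecke algebras [Le24].

Less is known about its global topology. For $n=1$ it is a disjoint union of copies of $\mathbb G_m\times B\mathbb G_m$, cf. [Ph22]. For $n=2$ and $K=\mathbb Q_p$, with fixed determinant, it maps continuously onto a chain of projective lines [DEG26]. We are not aware of any earlier computation of its étale cohomology for $n\ge2$. One difficulty is that semisimplification is discontinuous: a family of reducible representations can specialize to an irreducible one.

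Let $T_q$ be the mapping torus of the self-map $z\mapsto z^q$ of the circle. It is a classifying space for the discretized tame Weil group $\mathbb Z[1/q]\rtimes\mathbb Z$. Our main result (Thm. 6.3) is an isomorphism
$$H^i(\mathcal X_n,\mathbb Z/\ell^r)\simeq H^i\big(\mathrm{Map}(T_q,BU(n)),\mathbb Z/\ell^r\big)\qquad\text{for }\ell\ne p\text{ and }i\le 2d+2-n^2 .$$
There is no hypothesis on $p$ or on the ramification of $K$, and no genericity condition. In this range, the rational cohomology of each connected component is
$$\mathbb Q_\ell[c_1,\dots,c_n]\otimes\textstyle\bigwedge(b_1,\dots,b_n),\qquad \deg c_j=2j,\quad \deg b_j=2j-1$$
(Cor. 6.4). This is an analogue of the formula of Atiyah and Bott for bundles on a curve [AB83]. We prove nothing above the stated bound, so the result is empty when $d$ is small compared with $n^2$.

The proof compares $\mathcal X_n$ with the stack $\mathcal R_n$ of étale $\varphi$-modules of Pappas and Rapoport [PR09]. The latter is a twisted adjoint quotient of a loop group, and its cohomology can be computed in all degrees (Prop. 6.2). We start by defining a real-valued height for $\varphi$-modules. It singles out homeomorphic closed substacks of $\mathcal X_n$ and $\mathcal R_n$. We cut their complements into *layers*. On a layer, each representation has a canonical subrepresentation, and the resulting extension class can be moved in many directions without leaving the layer.

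Such mobility controls cohomology with compact supports, whereas we need ordinary cohomology. The link is our second main result (Thm. 7.2): a module over a valued field extends over the valuation ring if and only if it is semistable of degree zero for the valuations of its Frobenius eigenvalues. This reduces the problem to varieties of semistable modules over finite-dimensional algebras, where we use Harder–Narasimhan strata, as in [AB83], and Braden's theorem [Br03].

Three further ingredients come from integral $p$-adic Hodge theory. The submodule of 3.2 is a version for real norms of the multiplicative part of a Breuil–Kisin module [Ki09]. The Galois action of 3.6 is the canonical action of Caruso and Liu [CL11], cf. also [EG23, §4.5]. The appendix adapts Kisin's proof that weakly admissible modules are admissible [Ki06], which rests on Kedlaya's slope theory.

Notation: We write $d=ef$ and $q=p^f$. We fix a uniformizer $\pi$ and set $K_\infty=K(\pi^{1/p^\infty})$. We put $\Lambda=\mathbb Z/\ell^r$ with $\ell\neq p$. Locally closed subsets $S$ carry their reduced structure, and $\Lambda_S$ is the constant sheaf on $S$ extended by zero. A *trait* is a point with values in $O=k[[t]]$. We write $F=\mathrm{Frac}(O)$, and we replace $F$ by a finite extension whenever convenient.

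## 2 Some reminders on families of mod $p$ Galois representations

**2.1. The two stacks.** Let $A$ be a $k$-algebra. An étale $\varphi$-module of rank $n$ over $A$ is a projective module $M$ of rank $n$ over
$$(\mathbb F_q\otimes_{\mathbb F_p}A)((u))=\textstyle\prod_{\mathbb Z/f}A((u)),$$
with a semilinear map $\varphi$ whose linearization is bijective. Here $\varphi$ is the identity on $A$ and the $p$-th power on $\mathbb F_q((u))$. We view $M$ as a $\mathbb Z/f$-graded $A((u))$-module. It is equivalent to give the pair $(M_0,\varphi^f)$.

These modules form a stack $\mathcal R_n$. It is an increasing union of closed algebraic substacks of finite type over $k$, with affine diagonal. Each of them has a proper cover on which the universal module is Zariski locally free [PR09], [EG21, §5.4]. The $k$-points of $\mathcal R_n$ are the representations of $G_{K_\infty}$.

Let $\mathcal X_n$ be the reduced special fibre, over $k$, of the stack of étale $(\varphi,\Gamma)$-modules. It is algebraic and of finite type, with affine diagonal [EG23].

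For $A$ of finite type, étale $(\varphi,\Gamma)$-modules are equivalent to étale $\varphi$-modules over $\mathbb C_p^\flat\widehat\otimes A$ with a continuous semilinear action of $G_K$. The same holds for étale $\varphi$-modules and $G_{K_\infty}$, with $u=\pi^\flat$ [EG23, §2.7]. Restricting the action gives an exact faithful functor, and a morphism [EG23, §3.7]
$$\mathrm{res}:\mathcal X_n\longrightarrow\mathcal R_n .$$
An *object* will be a module of either kind.

**2.2. Morphisms.** For objects $D,D'$ over $A$, the functor $A'\mapsto\mathrm{Hom}(D_{A'},D'_{A'})$ is an affine $A$-scheme of finite presentation [EG21, §5.4], [EG23, §3.2]. Multiplication by scalars contracts it to the zero section. Hence, for a non-zero-divisor $\varpi\in A$,
$$\mathrm{Hom}(D_{A[1/\varpi]},D'_{A[1/\varpi]})=\mathrm{Hom}(D,D')[1/\varpi].\tag{2.2.1}$$
The rank of a morphism is lower semicontinuous on this scheme.

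**2.3. Simple objects.** An irreducible $k$-representation of $G_K$ or of $G_{K_\infty}$ is tame, and is induced from a character of an unramified extension. Since $K_\infty/K$ is totally wildly ramified, res identifies the simple objects on the two sides. A simple $\varphi$-module over $k$ has a homogeneous basis in which $\varphi$ is a monomial matrix.

We write $D\langle\lambda\rangle$ for the object obtained from $D$ by multiplying $\varphi$ by a unit $\lambda$. Over $k$, there are finitely many simple objects of each rank up to such twists.

**2.4. Transfer.** Fix affine atlases for finitely many closed substacks of finite type of the stacks above. By 2.2, assertions about objects of these substacks and their morphisms become first-order assertions with parameters in $k$. We use two consequences.

First, over algebraically closed fields such assertions define constructible sets, and their validity can be checked over $k$. A constructible set is closed as soon as it is stable under specialization along traits.

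Second, an assertion involving a valuation ring holds in all algebraically closed non-trivially valued extensions of $k$ as soon as it holds in the algebraic closure of $k((t))$ [Ro56].

## 3 The height of an étale $\varphi$-module

In this section, $M$ is an étale $\varphi$-module over an algebraically closed field $\kappa\supset k$.

**3.1. Norms.** A *norm* on $M$ is a function
$$v\Big(\sum a_je_j\Big)=\min_j\big(\mathrm{ord}_u(a_j)+w_j\big),$$
where $(e_j)$ is a homogeneous $\kappa((u))$-basis, called orthogonal, and the *weights* $w_j$ are real numbers. Any two norms have a common orthogonal basis, and every graded subspace has an orthogonal complement. So norms pass to subquotients and direct sums, and two norms have a minimum and a least upper bound $v\vee v'$.

Let $\varphi^*v$ be the norm with orthogonal basis $(\varphi e_j)$ and weights $pw_j$. The operation $\varphi^*$ commutes with the preceding constructions. We call $v$ *$h$-bounded* if
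$$\varphi^*v\le v\le\varphi^*v+h .$$
In terms of the matrix $\Phi$ of $\varphi$, this means
$$\mathrm{ord}_u\Phi_{ij}\ge pw_j-w_i,\qquad \mathrm{ord}_u(\Phi^{-1})_{ij}\ge w_j-pw_i-h.\tag{3.1.1}$$
The *height* $\mathrm{ht}(M)$ is the infimum of the $h$ for which an $h$-bounded norm exists. The modules of height $\le h$ are stable under subquotients, direct sums and twists. By 2.3, simple objects over $k$ have height $0$.

Replacing $v$ by $v-c$ adds the constant $(p-1)c$ to $v-\varphi^*v$.

**3.2. The unit-root part.** Suppose that $\varphi^*v\le v$, and set $\mathrm{gr}^w=M_{\ge w}/M_{>w}$. For a weight $w\in\mathbb Z_{(p)}$, choose a multiple $m$ of $f$ with $(p^m-1)w\in\mathbb Z$. The $\kappa$-linear operator
$$\psi=u^{(1-p^m)w}\varphi^m$$
preserves $M_{\ge w}$ and is topologically nilpotent on $M_{>w}$. Therefore $U_w=\bigcap_j\psi^j(M_{\ge w})$ maps isomorphically onto the part of $\mathrm{gr}^w$ on which $\psi$ is bijective.

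We have $uU_w=U_{w+1}$ and $\varphi U_w=U_{pw}$. So the $U_w$ span a subobject $U(v)$, on which $v$ is $0$-bounded. A morphism which does not decrease norms preserves these subobjects.

If $v$ is $0$-bounded, then multiplication by $p$ permutes its weights modulo $\mathbb Z$, and $U(v)=M$. In general, it follows that $U(v)$ is the largest subobject carrying a $0$-bounded norm $\le v$.

**3.3. Lemma.** *Let $h>0$.*

1. *The infimum defining the height is attained. On a substack of finite type, the height is a constructible function with finitely many values.*
2. *If $\mathrm{ht}(M)\le h$, there is a smallest subobject $L_h(M)$ among the $U(v)$ with $v$ $h$-bounded. It is functorial and constructible in $M$. Its rank does not increase on passing to a subquotient.*
3. *We have $L_h(M)=0$ if and only if $\mathrm{ht}(M)<h$.*

*Proof.* (1) Normalize the weights to lie in $[0,1]$, and bound $h$. Then only finitely many systems of integral lower bounds occur in (3.1.1). The pairs $(w,h)$ for which a given system implies (3.1.1) form a compact set, on which $h$ has a minimum. The height of $M$ is the least of these minima, over the systems realized by $M$.

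A change of $\Phi$ by a sufficiently high power of $u$ is undone by a change of basis congruent to $1$ modulo $u$ [PR09, §2]. So the modules realizing a given system are parametrized by a scheme of finite type.

(2) Let $\alpha:M\to M'$ be a morphism, and let $v,v'$ be $h$-bounded norms on $M,M'$. The norm $v''=\min(v,v'\circ\alpha)$ is $h$-bounded, being induced on the graph of $\alpha$. Moreover
$$U(v'')\subset U(v)\cap\alpha^{-1}U(v').$$
This gives both existence and functoriality. For an induced norm on a subquotient, each $\mathrm{gr}^w$ is a subquotient of the original one. This gives the assertion on ranks.

For constructibility, use the last description of $U(v)$ in 3.2. The weights of $0$-bounded norms lie in a finite set modulo $\mathbb Z$. Comparing such a norm with $v$ therefore involves, again, finitely many systems of integral bounds on a matrix.

(3) If $\mathrm{ht}(M)<h$, subtracting a small constant from a norm yields an $h$-bounded norm with $v\ge\varphi^*v+\varepsilon$. Then $U(v)=0$.

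Conversely, let $v$ be $h$-bounded with $U(v)=0$. The weights are finite in number modulo $\mathbb Z$, and those which are periodic under multiplication by $p$ lie in $\mathbb Z_{(p)}$. So some $\varphi^m$ kills every $\mathrm{gr}^w$, which means that $v\ge\varphi^{m*}v+\varepsilon$ for some $\varepsilon>0$. Set $\varepsilon_0=0$ and $\varepsilon_{i+1}=p\varepsilon_i+\delta$, with $0<\delta<h$ so small that $\varepsilon_m\le\varepsilon$. The norm
$$v'=\bigvee_{0\le i<m}(\varphi^{i*}v+\varepsilon_i)$$
satisfies $\varphi^*v'+\delta\le v'\le\varphi^*v'+h$. After adding a constant, it is $(h-\delta)$-bounded. ∎

**3.4. Lemma.** *Let $M$ be an étale $\varphi$-module over $O$ with $\mathrm{ht}(M_{\overline F})\le h$. Then $\mathrm{ht}(M_k)\le h$ and*
$$\mathrm{rk}\,L_h(M_k)\le\mathrm{rk}\,L_h(M_{\overline F}).$$
*If equality holds, these two subobjects are the fibres of a saturated subobject of $M$.*

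*Proof.* Choose an $h$-bounded norm $v$ with $U(v)=L_h(M_{\overline F})$. Since the affine flag variety is ind-proper, $v$ has an orthogonal basis which is a basis of $M$ over $O((u))$. The inequalities (3.1.1) specialize, and give an $h$-bounded norm $\bar v$ on $M_k$.

Now each $\mathrm{gr}^w$ is finite free over $O$. It is the sum of a part on which $\psi$ is bijective and a part on which $\psi$ is nilpotent modulo $t$. As in 3.2, the first parts lift, and the lifts span a saturated subobject of $M$. Its special fibre is $U(\bar v)\supset L_h(M_k)$, and its generic fibre is contained in $U(v)$. ∎

Consequently the modules of height $\le\eta$ form a closed substack $\mathcal R_n^{\le\eta}$ of finite type. These substacks exhaust $\mathcal R_n$ up to nilpotents.

**3.5. Lemma.** *Let $L_0$ and $Q$ be simple $\varphi$-modules over $k$. In $\mathrm{Ext}^1(Q,L_0)$, the extensions of height $\le\eta$ form a finite-dimensional subspace. Those of height $<e$ form a subspace of dimension at least $d+\dim\mathrm{Hom}(Q,L_0)$.*

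*Proof.* Both sets are subspaces, since a Baer sum is a subquotient of a direct sum. Give $L_0$, $Q$ and their internal Hom $T$ their $0$-bounded norms, all denoted by $v_0$. Then $\mathrm{Ext}^1(Q,L_0)=T/(\varphi-1)T$, where $\tau\in T$ corresponds to
$$\varphi(x,y)=(\varphi x+\tau\varphi y,\ \varphi y).$$

The operation $\varphi^*$ multiplies the distance between two norms by $p$. So an $\eta$-bounded norm on an extension induces norms on $L_0$ and $Q$ within $\eta/(p-1)$ of $v_0$. An orthogonal splitting then gives a representative $\tau$ with $v_0(\tau)$ bounded below in terms of $\eta$. As $\varphi-1$ is bijective on $T_{>0}$, the first assertion follows.

Put $r_0=pe/(p-1)$. If $v_0(\tau)\ge-r$ with $0\le r<r_0$, the norm $\min(v_0(x),v_0(y)-r/p)$ is $(r-r/p)$-bounded, and $r-r/p<e$. The cokernel of
$$\varphi-1:T_{>-r_0/p}\longrightarrow T_{>-r_0}$$
injects into $T/(\varphi-1)T$, and the kernel is $\mathrm{Hom}(Q,L_0)$. The difference of their dimensions is
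$$\dim_k T_{>-r_0}/T_{>-r_0/p}=e\dim_{k((u))}T\ge ef.\qquad∎$$

**3.6. Proposition.** *There is an exact functor $\sigma$ from $\varphi$-modules of height $<e$ to étale $(\varphi,\Gamma)$-modules, with $\mathrm{res}\circ\sigma=\mathrm{id}$. It is constructible. It is also defined over traits, compatibly with passage to the two fibres.*

*Proof.* Perturbing the weights, we find a basis satisfying (3.1.1) with $w_j\in\mathbb Z_{(p)}$ and with $h<e$ rational. Over a trait, such a basis exists by the proof of 3.4. We may assume that $\Phi$ is defined over a finitely generated $k$-algebra $A$.

Extend scalars to $\mathbb C_p^\flat\widehat\otimes A$, so that $\varphi$ becomes bijective. The vectors $u^{-w_j}e_j$ span a lattice $\mathfrak M$ with $u^h\mathfrak M\subset\varphi\mathfrak M\subset\mathfrak M$.

For $g\in G_K$, let $g_0$ be the $g$-semilinear map fixing the $e_j$. Since $g(u)/u\equiv1$ modulo $u^{r_0}$, we have $g_0\varphi\equiv\varphi g_0$ modulo $u^{r_0}$ on $\mathfrak M$. Put $\delta=e/(p-1)$, so that
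$$h/(p-1)<\delta\le r_0-h .$$
The operation $\alpha\mapsto\varphi\alpha\varphi^{-1}$ turns a congruence modulo $u^a$ into one modulo $u^{pa-h}$. It therefore preserves and contracts the set of $g$-semilinear maps congruent to $g_0$ modulo $u^\delta$.

Its unique fixed points define a continuous action of $G_K$ which commutes with $\varphi$ and extends the given action of $G_{K_\infty}$. By 2.1, this defines $\sigma(M)$ over $A$.

A morphism which does not decrease norms commutes with $g_0$ modulo $u^{r_0}$. By the same contraction, it commutes with the new actions. The graph norm of 3.3 then shows that $\sigma$ is functorial and independent of choices. ∎

We call an extension of two simple objects *shallow* if it has height $<e$, or is the image under $\sigma$ of such an extension.

## 4 The decomposition into layers

From now on, $\mathcal Y$ denotes either the collection $(\mathcal X_n)_n$, or the collection $(\mathcal R_n^{\le\eta})_n$ for some $\eta\ge e$.

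**4.1. Degrees.** By 2.3 and 2.4, an object $D$ over an algebraically closed field has a composition series with factors $S_i\langle\lambda_i\rangle$, where the $S_i$ are simple over $k$. If the field carries a valuation, we set
$$\deg D=\sum_i\mathrm{rk}(S_i)\,\mathrm{val}(\lambda_i).$$
This is additive and is preserved by res. We call $D$ *weakly admissible* if $\deg D=0$ and all its subobjects have degree $\ge0$.

By Theorem 7.2, $D$ has a model over the valuation ring if and only if it is weakly admissible. Over a trait, a subobject of degree $0$ extends to a saturated subobject of any model.

**4.2. Semisimplification.** The semisimple objects of rank $n$ are the geometric points of a scheme $B=B_n$, which is a finite disjoint union of products of symmetric powers of $\mathbb G_m$. Let
$$\mathcal N\subset\mathcal Y_n\times B$$
be the graph of semisimplification, and let $\mathcal N_s$ be its fibre at a geometric point $s$ of $B$.

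The constructible set $\mathcal N$ is closed. Indeed, consider a trait of $\mathcal Y_n\times B$ whose generic point lies in $\mathcal N$. All the $\lambda_i$ are units, so a composition series extends over $O$. By (2.2.1), the special fibre of its $i$-th factor receives a non-zero map from the simple object $S_i\langle\bar\lambda_i\rangle$. This map is an isomorphism.

The projection $\mathcal N\to\mathcal Y_n$ is bijective on geometric points, but it need not be a homeomorphism.

**4.3. Definition.** *A* layer *is a locally closed subset $S\subset\mathcal Y_n$, together with a constructible choice of a subobject $L(D)\subset D$ of constant rank at each geometric point, such that:*

- **(L1)** *at every $k$-point, $0\ne L(D)\subset\mathrm{rad}\,D$;*
- **(L2)** *along every trait in $S$, the two values of $L$ are the fibres of a saturated subobject;*
- **(L3)** *let $D$ be a $k$-point of $S$, let $L=L(D)$, let $L_0$ be a simple subobject of $L$, and let $Q$ be a simple quotient of $D/L$. Let $D'$ be obtained by adding to the class of $D$ in $\mathrm{Ext}^1(D/L,L)$ the image of a shallow class in $\mathrm{Ext}^1(Q,L_0)$. Then $D'\in S$ and $L(D')=L$.*

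The next two lemmas will provide (L3) and (L2).

**4.4. Lemma.** *Let $\mathcal C$ be a class of representations stable under subquotients and direct sums. Let $L$ be a subfunctor of the identity of $\mathcal C$ whose rank does not increase on subquotients. Suppose that $V\in\mathcal C$ and $L(V)\subset W\subset V$. Let $E\in\mathcal C$ be an extension of a quotient $Q$ of $V/W$ by a subobject of $W$, with $L(E)=0$. Let $V'$ be obtained by adding the image of the class of $E$ to the class of $V$ in $\mathrm{Ext}^1(V/W,W)$. Then $V'\in\mathcal C$, and $L(V')=L(V)$ inside $W$.*

*Proof.* The representation $V'$ is a quotient of $V''=V\times_QE\subset V\oplus E$. Hence
$$\mathrm{rk}\,L(V')\le\mathrm{rk}\,L(V'')\le\mathrm{rk}\,L(V).$$
Since $V$ is likewise a subquotient of $V'\oplus E$, these ranks are equal. Thus $L(V'')=L(V)\oplus0$. This subobject injects into $V'$ and lands in $L(V')$, which has the same rank. ∎

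If $D$ is a $(\varphi,\Gamma)$-module over a field and $W\subset\mathrm{res}\,D$, we write $\widetilde W$ for the smallest subobject of $D$ whose restriction contains $W$.

**4.5. Lemma.** *Let $D$ be a $(\varphi,\Gamma)$-module over $O$, and let $W\subset\mathrm{res}\,D$ be a saturated subobject. Then $\widetilde{W_{\overline F}}$ extends to a saturated subobject of $D$ whose special fibre contains $\widetilde{W_k}$.*

*Proof.* It suffices to show that $D'=\widetilde{W_{\overline F}}$ has degree $0$. All subobjects of $D'$ have degree $\ge0$. Let $D''$ be the largest one of degree $0$.

The Harder–Narasimhan factors of $D'/D''$ are twists of weakly admissible objects by scalars of positive valuation. The functor res preserves weak admissibility, because it preserves the existence of a model. So every non-zero subobject of $\mathrm{res}(D'/D'')$ has positive degree.

On the other hand, every quotient of $W_{\overline F}$ has degree $\le0$. Hence $W_{\overline F}\subset\mathrm{res}\,D''$, and $D'=D''$. ∎

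Let $\mathcal R_n^\circ$ be the locus of height $<e$. It is closed by 3.3 and 3.4. Let $\mathcal X_n^\circ$ be its image under $\sigma$. We write $\mathcal Y_n^\circ$ for either of them.

**4.6. Proposition.** *The subset $\mathcal Y_n^\circ$ is closed. There is a finite chain of closed subsets from $\mathcal Y_n^\circ$ to $\mathcal Y_n$ whose successive differences are layers.*

*Proof.* **The case of $\varphi$-modules.** To a module $M$ of height $h\ge e$, attach the pair $(h,\mathrm{rk}\,L_h(M))$. By 3.3 and 3.4, this pair takes finitely many values and is lower semicontinuous for the lexicographic order. On its level sets, take $L=L_h$.

Then $L\neq0$ by 3.3(3), and $L\subset\mathrm{rad}\,M$ because $M/\mathrm{rad}\,M$ has height $0$. Property (L2) is 3.4. Property (L3) follows from 4.4, since $L_h$ vanishes on shallow extensions.

**The case of $(\varphi,\Gamma)$-modules of height $\ge e$.** Put $h=\mathrm{ht}(\mathrm{res}\,D)$ and $W=L_h(\mathrm{res}\,D)$. We use the triple $(h,\mathrm{rk}\,W,\mathrm{rk}\,\widetilde W)$, and take $L(D)=\widetilde W$.

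Lower semicontinuity and (L2) follow from 3.4 and 4.5. Property (L1) is proved as before. By 4.4, a modification as in (L3) changes neither $h$ nor the subobject $W\subset\mathrm{res}\,L(D)$. Hence it does not change $\widetilde W$.

**The case of $(\varphi,\Gamma)$-modules of height $<e$.** Let $\Delta$ be the diagonal in $\mathrm{res}(\sigma(\mathrm{res}\,D)\oplus D)$, and set
$$L(D)=\ker\big(\widetilde\Delta\to\sigma(\mathrm{res}\,D)\big)\subset D .$$
By 3.6 and 4.5, the rank of $L(D)$ is lower semicontinuous, and (L2) holds on its level sets. It vanishes exactly on $\mathcal X_n^\circ$, which is therefore closed.

At a $k$-point, let $\rho$ and $\rho^\sigma$ be the two actions of $G_K$ on the same vector space. Then
$$L(D)=\sum_{g\in G_K}\mathrm{im}\big(\rho(g)-\rho^\sigma(g)\big).$$
So $L$ is a subfunctor which preserves surjections, and it vanishes on semisimple objects and on shallow extensions. This gives (L1), and (L3) follows from 4.4. ∎

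**4.7. Proposition.** *The morphism $\mathrm{res}:\mathcal X_n^\circ\to\mathcal R_n^\circ$ is a representable universal homeomorphism.*

*Proof.* It is representable because res is faithful. By 3.6, it is an equivalence on geometric points, and traits lift.

It remains to check separatedness. Let $D,D'$ be objects over $O$, and let $\alpha$ be an isomorphism of their generic fibres such that $\mathrm{res}\,\alpha$ extends to an isomorphism over $O$. Choose $m\in\mathbb Z$ minimal such that $t^m\alpha$ extends. Its reduction is non-zero, hence so is that of $t^m\,\mathrm{res}\,\alpha$. Thus $m=0$, and the same applies to $\alpha^{-1}$. ∎

## 5 The cohomology of a layer

This section is devoted to the following estimate.

**5.1. Theorem.** *For every layer $S\subset\mathcal Y_n$,*
$$H^i(\mathcal Y_n,\Lambda_S)=0\qquad\text{for } i<2d+4-n^2 .$$

We first fix the semisimplification, then let it vary over a valuation ring, and finally treat the general case.

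### The case of fixed semisimplification

**5.2. Lemma.** *Let $s\in B(k)$. There is a finite-dimensional $k$-algebra $\mathcal A$ such that $\mathcal N_s=[N/GL_n]$, where $N$ is the affine variety of $\mathcal A$-module structures on $k^n$ with semisimplification $s$.*

*Proof.* Consider the representations which belong to $\mathcal Y$, have Loewy length $\le n$, and have all their constituents in $s$. They are stable under subquotients and direct sums. The extension spaces between simple objects in this category are finite-dimensional: for $G_K$ by finiteness of Galois cohomology, and for $\mathcal R^{\le\eta}$ by 3.5. So they are the modules over a finite-dimensional quotient $\mathcal A$ of the group algebra.

Fontaine's functor $V\mapsto D(V)$ is fully faithful on families of $\mathcal A$-modules. It gives a surjective monomorphism $[N/GL_n]\to\mathcal N_s$. We check that it is proper.

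Let $V$ be a module over $\mathcal A\otimes F$, and let $D$ be a model of $D(V)$ over $O$. By (2.2.1), there is an $\mathcal A$-stable lattice $V_0\subset V$ with $t^mD(V_0)\subset D\subset D(V_0)$. Then $D/t^mD(V_0)$ is a subobject of $D(V_0/t^m)$, which is an object over $k$. So $D$ comes from an $\mathcal A$-stable lattice. ∎

**5.3. Constant terms.** Consider a product $N=N_1\times\dots\times N_a$ of such varieties, with group $G=\prod GL_{n_i}$ and $\sum n_i=n$. A cocharacter of $G$ determines a parabolic subgroup $P$ with Levi factor $G^0$, a fixed locus $N^0$, and attracting and repelling varieties
$$N^0\xleftarrow{\ p^\pm\ }N^\pm\xrightarrow{\ i^\pm\ }N .$$
For a $G$-equivariant constructible complex $\mathcal F$ on $N$, set
$$\mathrm{CT}(\mathcal F)=p^-_!\,i^{-*}\mathcal F\,[2\dim G/P].$$
These functors are transitive, by base change. Braden's theorem [Br03], in the form of [Ri19], gives a natural isomorphism $p^+_*i^{+!}\mathcal F\simeq p^-_!i^{-*}\mathcal F$. We also use the contraction lemma: $p^+_*\mathcal G\simeq\mathcal G|_{N^0}$ for an equivariant complex $\mathcal G$ on $N^+$.

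Let $\theta$ be an additive real-valued function on modules. Let $N^{ss}$ be the open subset where, in each factor, every non-zero submodule has slope $\theta/\dim$ at least that of the module. Its complement is stratified by Harder–Narasimhan type, cf. [Re03].

**5.4. Lemma.** *Let $z$ be the semisimple point of $N$.*

1. *We have $R\Gamma_G(N,\mathcal F)=R\Gamma(B\mathrm{Aut}(z),\mathcal F_z)$.*
2. *Suppose that, for every cocharacter including the trivial one, the stalks of $\mathrm{CT}(\mathcal F)$ at semisimple points lie in degrees $\ge m$. Then $R\Gamma_G(N^{ss},\mathcal F)$ lies in degrees $\ge m-n+a$.*

*Proof.* (1) Stratify $N$ by the dimensions of the socles. It suffices to show that $R\Gamma_G(N,\mathcal F)=0$ when $\mathcal F$ is extended by zero from a stratum of non-semisimple modules.

The socle lifts this stratum to a locally closed subset of $[N^+/P]$, the stack of modules with a submodule of the given dimension. This stack is proper over $[N/G]$. The lifted stratum does not meet $N^0$, since the socle of a module cannot be a proper direct summand. The contraction lemma gives the vanishing.

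(2) We use descending induction on $a$. Up to a universal homeomorphism, an unstable stratum is $[Y/P]$, where $Y$ is the preimage under $p^+$ of the semistable locus $Z^{ss}$ of a component $Z$ of $N^0$.

The map $[N/P]\to[N/G]$ is smooth of relative dimension $\dim G/P$. So the local cohomology of $\mathcal F$ along the stratum is
$$R\Gamma_P\big(Y,i^{+!}\mathcal F[2\dim G/P]\big)=R\Gamma_{G^0}\big(Z^{ss},\mathrm{CT}(\mathcal F)\big).$$
The variety $Z$ has at least $a+1$ factors. By induction, this complex lies in degrees $\ge m-n+a+1$. We conclude by (1) and the localization triangle. ∎

For a geometric point $s$ of $B$ and a function $\theta$ on its constituents, let $\mathcal N_s^\theta\subset\mathcal N_s$ be the semistable locus if $\theta(s)=0$, and the empty set otherwise.

**5.5. Proposition.** *Let $S$ be a layer and let $s$ be a geometric point of $B$. Then $R\Gamma(\mathcal N_s,\Lambda_S)=0$, and $R\Gamma(\mathcal N_s^\theta,\Lambda_S)$ lies in degrees $\ge 2d+3-n^2$.*

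*Proof.* Spread out the distinct constituents of $s$ over an integral $k$-scheme of finite type. The semistable locus is open in the resulting family, because subobjects specialize as in 4.2. Apply generic base change [De77] to a simplicial atlas, in a bounded range of degrees. This reduces us to $s\in B(k)$.

The first assertion follows from 5.4(1) and (L1).

For the second, fix a flag $(V^j)$ in $V=k^n$ and semisimple module structures on its graded pieces. Let $Z$ be the variety of module structures on $V$ which preserve the flag, induce the given structures on the graded pieces, and belong to $S$. We claim that
$$H^i_c(Z,\Lambda)=0\qquad\text{for } i<2d+2.\tag{5.5.1}$$
Since $2\dim G/P\le n(n-1)$, we may then apply 5.4(2) with $a=1$ and $m=2d+2-n(n-1)$. This gives the stated bound.

By (L2), the subspace $L$ defines a morphism from $Z$ to a Grassmannian, up to a universal homeomorphism. The vanishing (5.5.1) can be checked on its fibres, so we fix $L\subset V$.

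Let $j$ be minimal such that $L\cap V^j\neq0$. Then $L+V^j\ne V$. Indeed, $L\subset\mathrm{rad}\,V$ would otherwise give $V^j=V$, and hence $L\subset\mathrm{rad}\,V\subset V^{j-1}$.

Passing to fibres again, we fix the module structures on $L+V^j$ and on $V/(L\cap V^j)$. Choose a simple submodule $L_0$ of $L\cap V^j$ and a simple quotient $Q$ of $V/(L+V^j)$. By 3.5 and 3.6, the cocycles $\xi$ representing shallow extensions of $Q$ by $L_0$ form a vector space of dimension at least
$$d+\dim\mathrm{Hom}_k(Q,L_0)\ge d+1 .$$

View $\xi(g)$ as an endomorphism of $V$. It kills $L+V^j$ and takes values in $L\cap V^j$. So the translation $\rho\mapsto\rho+\xi$ preserves the flag, its graded pieces, and the two fixed structures. By (L3), it also preserves $S$ and $L$.

Our fibre is therefore a locally closed subset of an affine space, stable under translation by a linear subspace of dimension $d+1$. It has $\mathbb A^{d+1}$ as a factor, which proves (5.5.1). ∎

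### The case of a valuation ring

**5.6. Proposition.** *Let $C\supset k$ be an algebraically closed complete non-archimedean field, with residue field $\kappa$. Let $s\in B(C)$ and $\theta=\deg$. For a constructible sheaf $\mathcal F$ on $\mathcal Y_{n,C}$ supported on $\mathcal N_s$, the nearby cycles satisfy*
$$R\Gamma(\mathcal Y_{n,\kappa},R\Psi\mathcal F)\simeq R\Gamma(\mathcal N_s^\theta,\mathcal F).$$

*Proof.* We work with v-stacks over $C$ [Sch17], and fix a pseudo-uniformizer $\varpi\in C$. Let $\mathcal Y^+$ and $\mathcal Y^\Diamond$ be the v-stacks attached to
$$(R,R^+)\mapsto\mathcal Y_n(R^+)\qquad\text{and}\qquad(R,R^+)\mapsto\mathcal Y_n(R).$$
Huber's comparison theorems [Hu96, §§3.5, 3.8] identify nearby cycle cohomology with the cohomology of the generic fibre of the formal completion, and algebraic cohomology with that of the analytification. We apply them to the nerve of an atlas. The two sides of the proposition become
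$$R\Gamma(\mathcal Z,\mathcal F)\quad\text{and}\quad R\Gamma\big((\mathcal N_s^\theta)^\Diamond,\mathcal F\big),\qquad\text{where } \mathcal Z=\mathcal Y^+\times_{\mathcal Y^\Diamond}\mathcal N_s^\Diamond .$$

By 7.2(1), applied to valuations of arbitrary rank, $\mathcal Z$ maps onto $(\mathcal N_s^\theta)^\Diamond$ on points. On atlases this map is a smooth morphism of adic spaces, because the generic fibre of the completion of an affine atlas is open in its analytification. It is therefore a v-cover.

Thus we may work over an affinoid perfectoid $W$ on which the given object has a model $D_0$. We must show that
$$R\Gamma(W,\mathcal F)=R\Gamma(\mathcal Z_W,\mathcal F).$$
By (2.2.1), the sheaf of models $\mathcal Z_W$ is the increasing union of the open subsheaves
$$\mathcal Z_m=\{D_1:\ \varpi^mD_0\subset D_1\subset\varpi^{-m}D_0\}.$$
Here an inclusion means that the identity of the generic fibre extends to a morphism. It suffices to treat each $\mathcal Z_m$.

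Let $\mathbb B$ be the closed unit disc. Consider the subsheaf of $\mathcal Z_m\times\mathbb B\times_W\mathcal Z_m$ formed by the $(D_1,x,D_2)$ such that
$$(1,\ x\varpi^{-m}):D_1\oplus D_0\longrightarrow D_2$$
is defined over $R^+$ and is fibrewise surjective over $\mathrm{Spec}\,R^+$. By 7.2(3), its projection to $\mathcal Z_m\times\mathbb B$ is bijective when $R^+$ is a valuation ring of an algebraically closed field.

The same is then true when $R^+$ is a product of such rings. Indeed, the atlas and the Hom schemes are affine, surjectivity is a quasi-compact open condition, and the bound $m$ is uniform. Such products form a basis of the v-topology, so the projection is an isomorphism.

We obtain a morphism over $W$
$$\mathcal Z_m\times\mathbb B\longrightarrow\mathcal Z_m,\qquad(D_1,x)\longmapsto D_1+x\varpi^{-m}D_0 .$$
It is the identity at $x=0$, and it factors through $W$ at $x=1$. The closed disc is universally acyclic for our coefficients, since $\ell\ne p$. Hence $R\Gamma(\mathcal Z_m,\mathcal F)=R\Gamma(W,\mathcal F)$. ∎

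### The general case

**5.7. Proof of Theorem 5.1.** We first arrange that semisimplification is continuous on $S$. Let $a$ be the rank of $L$. By noetherian induction, $\mathcal Y_a$ and $\mathcal Y_{n-a}$ have finite stratifications such that the graph 4.2 is finite over each stratum.

Pull these back by $D\mapsto(L(D),D/L(D))$. By (L2), we obtain a stratification of $S$. Its strata are again layers, since the modifications in (L3) change neither $L(D)$ nor $D/L(D)$. We replace $S$ by one of them.

Now the graph $S'=\mathcal N\cap(S\times B)$ satisfies the valuative criterion over $S$. So $S'\to S$ is a universal homeomorphism. Choose a compactification $\overline B$ of $B$. For a quasi-compact and quasi-separated $\overline B$-scheme $W$, set
$$\mathbf H(W)=R\Gamma\big(\mathcal Y_n\times W,\ \Lambda_{S'}|_{\mathcal Y_n\times W}\big).$$
Since $\overline B$ is proper, $\mathbf H(\overline B)=R\Gamma(\mathcal Y_n,\Lambda_S)$. Put $m=2d+4-n^2$. We show that $\mathbf H(W)$ lies in degrees $\ge m$ for every $W$.

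If $W$ is a geometric point, then $\mathbf H(W)=0$ by 5.5.

Let $V$ be a valuation ring of rank one with algebraically closed fraction field. We may suppose that its generic point $s$ lies in $B$. The complex $\mathbf H(V)$ is the fibre product of the cohomologies of the two fibres over the cohomology of the nearby cycles. The first two vanish, and the third is unchanged by completing $V$. So 5.6 gives
$$\mathbf H(V)=R\Gamma(\mathcal N_s^\theta,\Lambda_S)[-1],$$
which lies in degrees $\ge m$ by 5.5.

Étale cohomology with torsion coefficients commutes with filtered colimits of rings and satisfies arc-descent [BM21]. The same holds for $\mathbf H$, by descent from an atlas. In particular, for a prime $\mathfrak p$ of a valuation ring $V$,
$$\mathbf H(V)=\mathbf H(V/\mathfrak p)\times_{\mathbf H(\kappa(\mathfrak p))}\mathbf H(V_{\mathfrak p}).$$
Induction on the rank and passage to the colimit give the bound for every valuation ring with algebraically closed fraction field.

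Finally, let $i$ be minimal such that the presheaf $H^i\mathbf H$ is non-zero. It is then a v-sheaf. Every $W$ has a v-cover by an affine scheme whose connected components are spectra of such valuation rings [BM21, §3]. If $i<m$, a section vanishes on each component, hence on an open and closed neighbourhood of each component, hence everywhere. Therefore $i\ge m$. ∎

## 6 Relation to the tame Weil group

**6.1.** Set $R\Gamma(\mathcal R_n,\Lambda)=R\varprojlim_\eta R\Gamma(\mathcal R_n^{\le\eta},\Lambda)$. Recall that $T_q$ is the mapping torus of $z\mapsto z^q$.

**6.2. Proposition.** *There is an isomorphism of graded rings*
$$H^*(\mathcal R_n,\Lambda)\simeq H^*\big(\mathrm{Map}(T_q,BU(n)),\Lambda\big).$$

*Proof.* Let $LG$ be the loop group $A\mapsto GL_n(A((u)))$. It acts on itself by
$$\Phi\longmapsto g(u)^{-1}\,\Phi\,g(u^q).$$
By 2.1, the map $LG\to\mathcal R_n$ is a v-cover, and its nerve is the simplicial ind-scheme $LG^{\bullet+1}$ of this action. So this nerve computes the cohomology of $\mathcal R_n$.

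The nerve is defined over $\mathbb Z[1/\ell]$. Modulo a pro-unipotent group, $LG$ is a $GL_n$-torsor over the affine Grassmannian, which is a union of projective schemes paved by affine spaces. Therefore the cohomology of each bounded part of $LG^j$ is locally constant over $\mathrm{Spec}\,\mathbb Z[1/\ell]$ and commutes with base change. The specialization isomorphisms respect the simplicial maps. So we may replace $k$ by $\mathbb C$.

Let $\mathcal K\subset LG(\mathbb C)$ be the group of polynomial loops in $U(n)$. It is stable under $u\mapsto u^q$. Its subgroup of based loops is homeomorphic to the affine Grassmannian, and its inclusion in the group $LU(n)$ of continuous loops is a homotopy equivalence [PrS86, §§8.3, 8.6]. Hence the three simplicial objects $LG^{\bullet+1}$, $\mathcal K^{\bullet+1}$ and $LU(n)^{\bullet+1}$ have the same cohomology.

The realization of the last one is the homotopy equalizer of the identity and of pull-back by $z\mapsto z^q$ on $BLU(n)=\mathrm{Map}(S^1,BU(n))$. This is $\mathrm{Map}(T_q,BU(n))$. ∎

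**6.3. Theorem.** *For $i\le2d+2-n^2$, the map $\mathrm{res}^*$ induces an isomorphism*
$$H^i\big(\mathrm{Map}(T_q,BU(n)),\Lambda\big)\xrightarrow{\ \sim\ }H^i(\mathcal X_n,\Lambda).$$
*These isomorphisms are compatible with cup products and with change of $r$.*

*Proof.* By 4.6 and 5.1, the relative cohomology of the pair $(\mathcal Y_n,\mathcal Y_n^\circ)$ lies in degrees $\ge2d+4-n^2$. This bound survives the derived limit over $\eta$. So the vertical maps in the commutative square
$$\begin{array}{ccc}
H^i(\mathcal R_n,\Lambda)&\longrightarrow&H^i(\mathcal X_n,\Lambda)\\
\downarrow&&\downarrow\\
H^i(\mathcal R_n^\circ,\Lambda)&\longrightarrow&H^i(\mathcal X_n^\circ,\Lambda)
\end{array}$$
are bijective in the stated range. The lower map is bijective by 4.7. We conclude by 6.2. ∎

**6.4. Corollary.** *Suppose that $n^2\le2d+2$. Then $\mathcal X_n$ has $q-1$ connected components. In degrees $\le2d+2-n^2$, the $\mathbb Q_\ell$-cohomology ring of each of them is*
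$$\mathbb Q_\ell[c_1,\dots,c_n]\otimes\textstyle\bigwedge(b_1,\dots,b_n),\qquad\deg c_j=2j,\quad\deg b_j=2j-1 .$$
*If $\ell\nmid q-1$, the same holds with coefficients in $\mathbb Z_\ell$.*

*Proof.* The two-dimensional complex $T_q$ has $H_1=\mathbb Z\oplus\mathbb Z/(q-1)$ and $H_2=0$. So the components of the mapping space are indexed by $H^2(T_q,\mathbb Z)=\mathbb Z/(q-1)$. Moreover, the projection $T_q\to S^1$ is a homology equivalence after inverting $q-1$.

Localization commutes with forming a component of the space of maps from a finite complex to a simply connected space [HMR75, Ch. II]. After inverting $q-1$, each component is therefore equivalent to $\mathrm{Map}(S^1,BU(n))$. The integral cohomology of this space is freely generated by the Künneth components $c_j,b_j$ of the universal Chern classes. It remains to pass to the limit over $r$ in 6.3. ∎

## 7 Appendix: A valuative criterion for étale $(\varphi,\Gamma)$-modules

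**7.1.** We keep the collection $\mathcal Y$ and the definitions of degree and weak admissibility from 4.1. No result of sections 4–6 is used here.

The underlying $\varphi$-module of a $(\varphi,\Gamma)$-module is of the kind described in 2.1, for the cyclotomic field of norms. We again write this field as $\mathbb F_q((u))$ with $q=p^f$, and replace a $\varphi$-module $M$ by the pair $(M_0,\phi)$ with $\phi=\varphi^f$.

Over a field, $\det M_0$ has a generator $y$ with $\phi y=\lambda u^by$. Indeed, every power series with constant term $1$ has the form $\phi(a)/a$. We then have $\deg M=\mathrm{val}(\lambda)/f$.

**7.2. Theorem.** *Let $C\supset k$ be an algebraically closed field with a non-trivial valuation ring $C^+$.*

1. *An object of $\mathcal Y_n(C)$ has a model in $\mathcal Y_n(C^+)$ if and only if it is weakly admissible.*
2. *If $D$ is an object over $O$, every subobject of degree $0$ of $D_F$ extends to a saturated subobject of $D$.*
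3. *Let $D_0,D_1\in\mathcal Y_n(C^+)$, and let $\beta:D_{0,C}\to D_{1,C}$ be a morphism. There is a unique model $D_2$ of $D_{1,C}$ such that $(1,\beta)$ extends to a morphism $D_1\oplus D_0\to D_2$ which is surjective on the special fibre. It is contained in every model to which $(1,\beta)$ extends.*

By 2.4, it suffices to work over $F=k((t))$ and its finite extensions. We use repeatedly that $O((u))=O[[u]][1/u]$ is a principal ideal domain.

For (3), equation (2.2.1) lets us form $D_2=D_1+\beta(D_0)$ inside $D_1[1/t]$. It is free, and it is étale because it is generated by the image of $\varphi$. Uniqueness follows from Nakayama's lemma. We turn to the other assertions.

**7.3. Necessity, and assertion (2).** Let $D$ be an object over $O$. It has degree $0$, since a unit of $O((u))$ has leading coefficient in $O^\times$.

Let $W\subset D_F$ be a subobject of rank $a$ and of degree $\le0$. The line $\wedge^aW_0$ is generated by a vector $y$ satisfying
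$$y=\lambda^{-1}u^{-b}\phi(y),\qquad\lambda^{-1}\in O .$$
In a basis of $\wedge^aD_0$, this expresses every sufficiently high coefficient of $y$ as an $O$-linear combination of earlier ones. So $y$ has bounded coefficients, and we may scale it to be integral and non-zero modulo $t$.

Since $D$ is étale, $\phi(y)$ is also integral and non-zero modulo $t$. Hence $\mathrm{val}(\lambda)=0$, which proves that $D_F$ is weakly admissible.

The Plücker vector $y$ also shows that $W\cap D$ has rank $a$. This submodule is saturated, and stable under $\varphi$ and, if present, $\Gamma$. It is étale, as is the quotient, since the product of the two determinants of $\phi$ is a unit.

**7.4. Sufficiency for $\varphi$-modules.** Let $M$ be a $\phi$-module over $F((u))$ of degree $0$, with no submodule of negative degree. The group $SL_n(F[u^{\pm1}])$ is $u$-adically dense in $SL_n(F((u)))$, since the latter is generated by elementary matrices. By 7.1 and the approximation used in 3.3(1), we may assume that $\phi$ has a matrix
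$$\Phi\in GL_n(F[u^{\pm1}]).$$

Let $\mathscr R$ be the Robba ring over $F$, with its bounded and integral subrings $\mathscr R^{bd}$ and $\mathscr R^{int}$. The matrix $\Phi$ defines a $\phi$-module $M_{\mathscr R}$. We use the following theorem of Kedlaya [Ke08, Thm. 1.7.1], which is valid in any characteristic:

> A $\phi$-module over $\mathscr R$ of degree $0$, with no saturated $\phi$-submodule of negative degree, has a basis in which the matrix of $\phi$ lies in $GL_n(\mathscr R^{int})$.

Here the degree is the Gauss valuation of the determinant of $\phi$.

*Step 1: saturated submodules descend.* The determinant of a saturated $\phi$-submodule of $M_{\mathscr R}$ of rank $a$ is generated by a vector $y$. With $\Psi=\wedge^a\Phi$, its class in projective space satisfies
$$\phi[y]=\Psi^{-1}[y].$$
Let $\mathscr M_\rho$ be the field of meromorphic functions on $\rho<|u|<1$. Then
$$\mathscr M_\rho=\bigoplus_{0\le i<q}u^i\,\phi(\mathscr M_{\rho^q}),$$
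compatibly with restriction. Suppose that $[y]$ is defined over $\mathscr M_\rho$. The affine coordinates of $\Psi^{-1}[y]$ then lie in the summand $i=0$, since they do so near the boundary. Hence $[y]$ is defined over $\mathscr M_{\rho^q}$. Iterating, we extend $[y]$ to the punctured open disc.

By [La62], we can represent $[y]$ there by analytic functions without common zero. This changes $y$ by a unit of $\mathscr R$. Now $\Psi\phi(y)=cy$, where $c$ is a unit on the punctured disc. Its Newton polygon shows that $c\in\lambda u^b(1+uO[[u]])$. Multiplying $y$ by an element of $1+uO[[u]]$, we may assume that $c=\lambda u^b$.

Write $y=\sum_{j\in\mathbb Z}y_ju^j$. The equation $\phi(y)=\lambda u^b\Psi^{-1}y$ gives a constant $c_0$ such that
$$|y_j|\le c_0\max_{|i-qj|\le c_0}|y_i| .$$
For $j\ll0$, iterating $m$ times bounds $|y_j|$ by $c_0^m\max_{i\le-q^m}|y_i|$. The coefficients $y_i$ decrease exponentially as $i\to-\infty$, so this bound tends to $0$.

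Thus $y$ has coordinates in $F((u))$. It satisfies the Plücker relations, so it defines a submodule of $M$, of degree $\mathrm{val}(\lambda)/f$. Therefore $\mathrm{val}(\lambda)\ge0$, and Kedlaya's theorem applies.

*Step 2: construction of the model.* Choose $U\in GL_n(\mathscr R)$ with $U^{-1}\Phi\,\phi(U)\in GL_n(\mathscr R^{int})$. Take $\rho<1$ close to $1$ and outside $|\overline F^\times|$.

The Laurent series converging at radius $\rho$ form a field in which $F[u^{\pm1}]$ is dense, and each non-zero element has a unique dominant monomial. Approximating elementary matrices, we find $V_0\in GL_n(F[u^{\pm1}])$ with $|V_0^{-1}U-1|_\rho<1$. Successive approximation then gives a factorization
$$V_0^{-1}U=V_+V_- ,$$
with $V_+$ invertible on $|u|\le\rho$ and $V_-$ invertible on $\rho\le|u|\le\infty$. The identity $V_+=V_0^{-1}UV_-^{-1}$ extends $V_+$ invertibly to the open unit disc.

Use $V_0V_+\in GL_n(F((u)))$ as a change of basis of $M$. The new matrix of $\phi$ and its inverse are analytic on the punctured disc, are meromorphic at $0$, and have entries in $\mathscr R^{bd}$. So this matrix lies in $GL_n(O((u))[1/t])$.

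We have thus descended $M$ to a $\phi$-module $M^b$ over $O((u))[1/t]$, such that $M^b\otimes\mathscr R^{bd}$ contains an étale $\mathscr R^{int}$-lattice $M^{int}$. For all $m$ we have $O((u))/t^m=\mathscr R^{int}/t^m$. Hence $M^b\cap M^{int}$ is a free $O((u))$-module which generates both $M^b$ and $M^{int}$. It is étale after inverting $t$ and after completing at $t$. So it is étale, and it is the required model.

**7.5. Sufficiency for $(\varphi,\Gamma)$-modules.** Let $D$ be a weakly admissible $(\varphi,\Gamma)$-module over $F$. The Harder–Narasimhan filtration of its underlying $\varphi$-module is $\Gamma$-stable, and is therefore trivial. By 7.4, this $\varphi$-module has a model $M$.

In a basis of $M$, the matrices of $\varphi$ and of $\gamma\in\Gamma$ satisfy
$$G_\gamma=\Phi\,\varphi(G_\gamma)\,\gamma(\Phi)^{-1}.$$
The pole orders of $\Phi$ and $\gamma(\Phi)^{-1}$ are bounded independently of $\gamma$. So there is a $j_0$ such that the coefficients of $G_\gamma$ in degrees $\ge j_0$ are $O$-linear combinations of earlier ones. In particular, every $G_\gamma$ has bounded coefficients.

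By continuity, $G_\gamma\equiv1$ modulo $u^{j_0}$ on an open subgroup $\Gamma_0\subset\Gamma$. This subgroup therefore preserves $M$, and it acts continuously. The finite sum
$$\sum_{\gamma\in\Gamma/\Gamma_0}\gamma M\subset M[1/t]$$
is then a $\Gamma$-stable étale model of $D$. Theorem 7.2 follows. ∎
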